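# Which meromorphic functions are Gauss maps of complete minimal surfaces?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Gauss maps of complete simply connected minimal surfaces. Every meromorphic function on the plane is one. A meromorphic function on the disc is one if and only if it is not a quotient of two functions in the Bergman space $A^2$. The criterion extends, with arbitrary flux, to all hyperbolic Riemann surfaces of finite topology and to minimal surfaces in $\mathbb R^n$. On a finitely punctured compact surface, every meromorphic function of order greater than $1/2$ at some puncture is the Gauss map of a complete minimal surface.

## 1. Introduction

Let $M$ be an open Riemann surface, $n\ge3$, and $Q=\{z_1^2+\dots+z_n^2=0\}\subset\mathbb{CP}^{n-1}$. A *lift* of a holomorphic map $G:M\to Q$ is a nowhere vanishing holomorphic $\mathbb C^n$-valued 1-form $\Phi$ with $[\Phi]=G$. Lifts exist, and any two differ by a zero-free holomorphic factor.

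The conformal minimal immersions with Gauss map $G$ are the maps $X=\operatorname{Re}\int\Phi$, where $\Phi$ is a lift with purely imaginary periods. The imaginary parts of the periods form the flux, and the induced length element is $|\Phi|/\sqrt2$. For $n=3$, $G$ is identified with a meromorphic function $g=a/b$ through
$$G=[\,b^2-a^2:i(b^2+a^2):2ab\,].$$
The vector on the right has norm $\sqrt2(|a|^2+|b|^2)$.

Call $G$ a **complete Gauss map** if it is the Gauss map of a complete conformal minimal immersion $M\to\mathbb R^n$. Alarcón and Lárusson [4] write that it is "a long-standing unsolved problem in the global theory of minimal surfaces to usefully characterise" these maps. See also Alarcón and López [5].

### Previous results

*Necessary conditions.* Osserman [11] showed that a complete Gauss map on the disc cannot have bounded characteristic. After work of Xavier [14], Fujimoto [7] proved that a nonconstant complete Gauss map omits at most four values. Weitsman and Xavier [13] found further restrictions.

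*Sufficient conditions.* Su and Li gave Nevanlinna-theoretic sufficient conditions on the plane and the disc (see [4, §1]). Alarcón, Fernández and López [2] constructed, on every $M$, a complete Gauss map omitting two values, and Castro-Infantes [6] added interpolation. López [10] constructed examples of arbitrary topology omitting four values.

*The space of Gauss maps.* If completeness is not required, every $G$ occurs (Alarcón, Forstnerič and López [3]). The full complete Gauss maps are dense among all full holomorphic maps and have the same weak homotopy type [4]. Here *full* means that the image lies in no hyperplane. For $n=3$ it means nonconstant.

### New results

Let $\mathbb D$ be the unit disc. Let $A^p(U)$ be the space of holomorphic functions in $L^p(U,dA)$, where $dA$ is Euclidean area.

**Theorem A.** *Every meromorphic function on $\mathbb C$, and more generally every holomorphic map $\mathbb C\to Q$, is a complete Gauss map.*

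**Theorem B.** *For a meromorphic function $g$ on $\mathbb D$, the following are equivalent.*

- (a) *$g$ is not a complete Gauss map.*
- (b) *$g$ is a quotient of two functions in $A^2(\mathbb D)$.*
- (c) *Each point of $\partial\mathbb D$ is the centre of a disc $U$ such that $g$ is a quotient of two functions in $A^2(U\cap\mathbb D)$.*
- (d) *There is $C$ such that $\operatorname{dist}_X(0,\partial\mathbb D)\le C|dX(0)|$ for every conformal minimal immersion $X$ with Gauss map $g$.*

*The same holds for $G:\mathbb D\to Q$ in any dimension, with quotients replaced by representations $G=[F_1:\dots:F_n]$ with all $F_i\in A^1$. Common zeros are allowed.*

Now let $M$ have finite topology. Then $M$ is a compact Riemann surface $\Sigma$ minus finitely many disjoint points and closed discs with analytic boundary. Each end is either *hyperbolic*, with a coordinate $s<|z|<1$ extending across $|z|=1$, or a *puncture*, with a coordinate $s<|z|<\infty$.

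Call $G$ *integrable* at a hyperbolic end if $G=[F_1:\dots:F_n]$ with all $F_i\in A^1(\{s'<|z|<1\})$ for some $s'<1$. For $n=3$ this is equivalent to $g$ being a quotient of $A^2$ functions there (see §6).

At a puncture, the measure $\mu=\frac1{2\pi}\Delta\log|\Phi/dz|\,dA$ depends only on $G$. Call the puncture *fast* if $\int|z|^{-1/2}d\mu$ diverges at $\infty$, and *slow* otherwise. In terms of the Nevanlinna characteristic, fast means $\int^\infty T(r)r^{-3/2}dr=\infty$. In particular, order greater than $1/2$ is fast.

**Theorem C.** *Let $M$ have finite topology and let $G:M\to Q$ be full.*

1. *If $M$ has a hyperbolic end, then $G$ is a complete Gauss map if and only if it is integrable at no hyperbolic end. In that case the flux can be prescribed arbitrarily.*
2. *If all ends are punctures and one of them is fast, then $G$ is a complete Gauss map, with arbitrary flux.*
3. *If all ends are slow punctures, then up to constant factors there are at most countably many lifts $\Phi$ with $|\Phi|$ complete. They are described in Lemma 11.*

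In case 3 only the classical period equations remain, as in the theory of finite total curvature. We do not solve those equations, so Osserman's three-value problem for finite total curvature is not settled here. We also do not treat infinite topology.

**Corollary D.** *A nonconstant meromorphic function $g$ on $\mathbb D$ is a complete Gauss map if $\int_0^1e^{2T(r,g)}dr=\infty$, or if it takes some value on a non-Blaschke sequence contained in a Stolz angle.*

For example, $\sin\frac1{1-z}$ is a complete Gauss map on $\mathbb D$, although it is holomorphic at every boundary point but one.

**Corollary E.** *Let $M$ have finite topology and a hyperbolic end. Given any three or four points of the sphere, there is a complete conformal minimal immersion $M\to\mathbb R^3$, with any prescribed flux, whose Gauss map omits exactly these points.*

Taking zero flux in Theorem C(1) shows that on these surfaces, full complete minimal surfaces and full complete null curves have the same Gauss maps. This answers the question in [4, Remark 1.6] for such $M$.

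### Method

There are two main tools. The first is an averaged inequality of Gehring–Hayman type [9]: a holomorphic disc of bounded intrinsic radius has integrable derivative. The second is a fixed point argument that makes the distances from a base point to all boundary points comparable. Together they convert non-integrability into length.

Classical facts on conformal maps and harmonic measure can be found in [8].

## 2. Length and area

In §§2–5, $\mathbb B$ is $\mathbb D$ or $\mathbb C$, $f:\mathbb B\to\mathbb C^n\setminus\{0\}$ is any holomorphic map, and $\rho=|f|$. The quadric plays no role. The lifts of $[f]$ are the forms $e^\psi f\,dz$ with $\psi$ holomorphic. So the question is whether $e^u\rho|dz|$ is complete for some harmonic function $u$.

Write $D_r=\{|z|<r\}$ and
$$R(u)=\sup\{\operatorname{dist}_{e^u\rho}(0,\partial D_r):\overline D_r\subset\mathbb B\}.$$
The metric is complete exactly when $R(u)=\infty$. The function $R$ is lower semicontinuous under locally uniform convergence.

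Call $\rho$ **tame** on a domain $U$ if $\int_Ue^u\rho\,dA<\infty$ for some harmonic $u$ on $U$. Tameness passes to subdomains. It is unchanged by conformal changes of variable and by replacing $\rho$ with $e^u\rho$, $u$ harmonic.

**Lemma 1.** *Let domains $U_k\ni0$ increase to $U$. Suppose $u_k$ is harmonic on $U_k$, $u_k(0)\ge-C$, and $\int_{U_k}e^{u_k}\rho\,dA\le C$. Then $\rho$ is tame on $U$.*

*Proof.* The submean inequality for $e^{u_k}$ bounds $u_k$ above on compact sets. By Harnack's inequality a subsequence converges to a harmonic function. Apply Fatou's lemma. ∎

The idea that integrability obstructs completeness goes back to Xavier [14]. We need the following $L^1$ form of it.

**Lemma 2.** *Let $H$ be subharmonic on $\mathbb D$, with $H(0)>-\infty$ and $\int_{\mathbb D}e^H\rho\,dA<\infty$. Then there is $C$ such that*
$$\operatorname{dist}_{e^u\rho}(0,\partial D_r)\le Ce^{u(0)}\tag{2.1}$$
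*for all $r<1$ and all $u$ harmonic on $D_r$ and continuous on $\overline D_r$.*

*Proof.* The integral $I=\int_{\mathbb D}e^H\rho|z|^{-1}dA$ is finite. Let $L$ be smaller than the distance in (2.1). By truncating and mollifying the distance function, we get a smooth $\chi$ with compact support in $D_r$, with $\chi(0)>L$ and $|\nabla\chi|\le2e^u\rho$.

For each regular value $t\in(0,L)$, the set $\{\chi=t\}$ contains a smooth Jordan curve $\Gamma$ around $0$. Let $\varphi$ map $\mathbb D$ conformally onto its interior, with $\varphi(0)=0$. The function $e^{(H-u)\circ\varphi}|\zeta\varphi'/\varphi|$ is subharmonic, so
$$\int_\Gamma e^{H-u}\frac{|dz|}{|z|}\ge2\pi e^{H(0)-u(0)}.$$
The coarea formula gives
$$2\pi Le^{H(0)-u(0)}\le\int e^{H-u}|\nabla\chi|\,\frac{dA}{|z|}\le2I.\qquad∎$$

A *regular density* is a positive continuous function $\sigma$ on $\overline{\mathbb D}$ which equals $|F|$ on $\mathbb D$ for some holomorphic $F:\mathbb D\to\mathbb C^n$. For $\xi\in\partial\mathbb D$, let $\ell_\sigma(\xi)$ be the distance from $0$ to $\xi$ in the metric $\sigma|dz|$. By continuity, it does not matter whether paths may touch $\partial\mathbb D$ before their endpoint. Put $\operatorname{rad}\sigma=\max_{\partial\mathbb D}\ell_\sigma$.

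The maximum principle and Cauchy's estimate give
$$\Big|\int_0^zF\Big|\le\operatorname{rad}\sigma,\qquad\sigma(0)\le\operatorname{rad}\sigma.\tag{2.2}$$

**Lemma 3.** *There is an absolute constant $C_0$ such that $\int_{\mathbb D}\sigma\,dA\le C_0\operatorname{rad}\sigma$ for every regular density $\sigma$.*

*Proof.* **Step 1.** We first prove a version of the classical lemma on Koebe arcs.

*For each $\delta>0$ there is $c(\delta)>0$ with the following property. If $\Psi$ is holomorphic on $\mathbb D$, $\Psi'(0)=1$ and $|\Psi(z)|\le(1-|z|)^{-2}$, then $\operatorname{diam}\Psi(\gamma)\ge c(\delta)$ for every compact path $\gamma\subset\mathbb D$ of diameter at least $\delta$.*

Otherwise there are $\Psi_k,\gamma_k$ with $\varepsilon_k=\operatorname{diam}\Psi_k(\gamma_k)\to0$. We may assume that $\Psi_k$ converges to a nonconstant $\Psi$. If infinitely many $\gamma_k$ meet a fixed compact set, suitable subpaths converge to a nondegenerate continuum in $\mathbb D$ on which $\Psi$ is constant. This is impossible, so $\min_{\gamma_k}|z|\to1$.

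After passing to a subsequence, all $\gamma_k$ cross a fixed narrow sector from one radius to the other. Let $V$ be the circular segment cut off by a chord whose endpoints $\alpha,\beta$ lie in the open arc of this sector. Choose $c_k\in\Psi_k(\gamma_k)$ and put
$$E_k(z)=(z-\alpha)^2(z-\beta)^2\,\frac{\Psi_k(z)-c_k}{1+|c_k|}.$$
Then $|E_k|\le16\varepsilon_k$ on $\gamma_k$, and $|E_k|\le C$ on the chord, where we take $C\ge1$.

Fix $z\in V$. For large $k$, the component of $V\setminus\gamma_k$ containing $z$ is relatively compact in $\mathbb D$. Let $\omega$ be the harmonic measure of the circular arc in $V$. The maximum principle gives
$$\log|E_k(z)|\le\log C+\omega(z)\log(16\varepsilon_k).$$
So $E_k\to0$ on $V$. This forces $(c_k)$ to be bounded and $\Psi$ to be constant, a contradiction.

**Step 2.** Put $A(z)=(1-|z|^2)\sigma(z)$. Let $d$ be the hyperbolic distance, normalized by $e^{d(0,z)}=\frac{1+|z|}{1-|z|}$. Call $w$ a *peak* if $A(z)\le A(w)e^{2d(z,w)}$ for all $z$.

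Given $z$, the function $w\mapsto A(w)e^{-2d(z,w)}$ attains its maximum. By the triangle inequality, a maximizer is a peak. Hence
$$\text{for each $z$ there is a peak $w$ with }A(z)\le A(w)e^{-2d(z,w)}.\tag{2.3}$$

Let $w$ be a peak. Let $\gamma\subset\mathbb D$ be a path whose image under $z\mapsto\frac{w-z}{1-\bar wz}$ has diameter at least $\delta$. Then
$$\int_\gamma\sigma|dz|\ge c(\delta)A(w).\tag{2.4}$$
Indeed, by Möbius invariance we may take $w=0$. Then $\sigma(z)\le2\sigma(0)(1-|z|)^{-3}$, and Step 1 applies to $\Psi=\sigma(0)^{-2}\int_0^z\langle F,F(0)\rangle$.

**Step 3.** For $k\ge0$, divide $\{2^{-k-1}<1-|z|\le2^{-k}\}$ by radii into $2^k$ congruent boxes $S$, and write $|S|=2^{-k}$. The boxes have uniformly bounded hyperbolic diameter. Let $A_S$ be the supremum of $A$ over the peaks in $S$, or $0$ if there are none. We have
$$\int_{\mathbb D}\frac{e^{-2d(z,w)}}{1-|z|^2}\,dA(z)\le(1-|w|^2)^2\int_{\mathbb D}\frac{1-|z|^2}{|1-\bar wz|^4}\,dA(z)\le C(1-|w|).$$
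Together with (2.3), this gives $\int\sigma\,dA\le C\sum_SA_S|S|$.

For $\xi\in\partial\mathbb D$, let $S_k(\xi)$ be the box of generation $k$ whose angular interval contains $\arg\xi$. Any path from $0$ to $\xi$ has a subpath of diameter at least $2^{-k-2}$ in the annulus $\{2^{-k-1}<|z-\xi|<2^{-k}\}$. On this annulus $|1-\bar wz|\le C2^{-k}$ for every $w\in S_k(\xi)$, so (2.4) applies with an absolute $\delta$. The annuli are disjoint, and therefore
$$\ell_\sigma(\xi)\ge c\sum_kA_{S_k(\xi)}.$$
Averaging over $\xi$ gives $\operatorname{rad}\sigma\ge c\sum_SA_S|S|$. ∎

## 3. Equalizing the distances to the boundary

Let $\mathcal P$ be the cone of nonnegative continuous functions on $\overline{\mathbb D}$ that are harmonic in $\mathbb D$, with the uniform topology.

**Lemma 4.** *Let $T$ be a compact convex subset of a Euclidean space. Let $\sigma_t$, $t\in T$, be regular densities, jointly continuous on $T\times\overline{\mathbb D}$, with $\int_{\partial\mathbb D}\sigma_t|dz|\le L$. Let $\theta>0$, and let $\Theta:T\times\mathcal P\to T$ be continuous. Then there are $t\in T$ and $p\in\mathcal P$ such that*
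$$\Theta(t,p)=t,\qquad\operatorname{rad}(e^p\sigma_t)\le4L,\qquad\min_{\partial\mathbb D}\ell_{e^{(1+\theta)p}\sigma_t}\ge L.$$

*Proof.* Choose constants with $0<m_0\le\sigma_t\le m_1$. Fix a Lipschitz function $\kappa:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2L]$ and to $0$ on $[3L,\infty)$. Let $B$ be large.

For continuous $b:\partial\mathbb D\to[0,B]$, let $p$ be its harmonic extension and put $\ell=\ell_{e^p\sigma_t}$. The map
$$(t,b)\mapsto\big(\Theta(t,p),\,B\,\kappa\circ\ell\big)$$
is continuous. Its image is relatively compact, because each $\ell$ is $m_1e^B$-Lipschitz in arclength. By Schauder's theorem it has a fixed point $(t,b)$.

*Upper bound.* The set $J=\{\ell\le3L\}$ is nonempty. Otherwise $b=0$, and since the circular means of $\sigma_t$ increase, some radius would have length at most $L/2\pi$. Outside $J$ we have $b=0$. So every point of the circle is joined to $J$ by an arc of length at most $L$. Thus $\ell\le4L$.

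*Lower bound.* There is nothing to prove at points where $\ell\ge L$. Suppose $\ell(\xi)<L$. Then $b=B$ on the arc centred at $\xi$ of half-length $\delta=Le^{-B}/m_1$.

If $|z-\xi|\le\delta/B$, the complementary arc has harmonic measure at most $C/B$ at $z$, with $C$ absolute. Hence $p(z)\ge B-C$. Every path from $0$ to $\xi$ therefore has $e^{(1+\theta)p}\sigma_t$-length at least
$$m_0e^{(1+\theta)(B-C)}\,\frac{\delta}{B}=c\,\frac{e^{\theta B}}{B},$$
where $c>0$ does not depend on $B$. This exceeds $L$ when $B$ is large. ∎

## 4. Constructing complete metrics

For $|\eta|=1$, consider the slit annulus $S(\eta,r)=\{z\in\mathbb B:|z|>r\}\setminus\mathbb R_+\eta$. Our hypothesis is:

**(N)** *There is $\eta$ such that $\rho$ is tame on none of the nonempty sets $S(\eta,r)$.*

For a closed disc $K$, let $\mathcal H(K)$ be the Banach space of continuous functions on $K$ that are harmonic in its interior. The map $Z$ below is needed only for Theorem C(2). Everywhere else $Z=0$.

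**Proposition 5.** *Assume (N). Let $K=\overline D_{r_0}\subset\mathbb B$. Let $E$ be a compact convex subset of a finite-dimensional space of harmonic functions on $\mathbb B$, and let $Z:\mathcal H(K)\to E$ be continuous. Then for all $\varepsilon,L>0$ there is a harmonic polynomial $u$ with*
$$|u|<\varepsilon\ \text{ on }K,\qquad R\big(u+Z(u|_K)\big)\ge L/2.$$

*Consequently, the harmonic functions $u$ for which $e^u\rho|dz|$ is complete form a dense $G_\delta$ set.*

*Proof.* The last assertion follows from the first, applied with $Z=0$ to each density $e^{u_0}\rho$, and Baire's theorem.

For the first assertion, fix $s>r_0$ with $\overline D_s\subset\mathbb B$. Increase $L$ so that $\int_{\partial D_s}e^w\rho|dz|\le L$ for all $w\in E$.

Let $N$ be large. Take a smooth partition of unity $\chi_1,\dots,\chi_N$ on $\partial D_s$ with bounded overlap, with supports of length $O(1/N)$, and with derivatives $O(N)$. Arrange that $\chi_j=1$ on an open arc $I_j$, the closures of these arcs being disjoint.

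We will attach a "tooth" to $D_s$ along each $I_j$. The depths of the teeth will then be chosen to make $N$ local averages of $u$ vanish.

**Step 1: the teeth.** Put $c_0=\min_{w\in E}w(0)-\log(4s)$. Suppose the first $j-1$ teeth have been attached to $D_s$, giving a Jordan domain with compact closure $Y\subset\mathbb B$.

From $\mathbb B\setminus Y$ remove a simple arc which starts on $\partial Y\setminus\overline{I_j}$ and eventually follows the ray $\mathbb R_+\eta$ to the ideal boundary. The remaining domain $W$ is simply connected and contains some $S(\eta,r)$. The arc $\overline{I_j}$ lies in a free circular boundary arc of $W$. So there is a conformal map $\tau_j:(0,1)\times(0,\infty)\to W$ which extends analytically across the base $(0,1)$ and maps it onto $I_j$.

For $0\le\gamma\in C_c^\infty(0,1)$, put
$$O(\gamma)=D_s\cup\tau_j\{x+iy:0\le y<\gamma(x)\}.$$
As $\gamma$ increases to infinity, these domains exhaust $D_s\cup I_j\cup W$, where $\rho$ is not tame. By Lemma 1 we can choose $\gamma_j$ so that
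$$\text{no harmonic $U$ on $O(\gamma_j)$ has }\ U(0)\ge c_0\ \text{ and }\int_{O(\gamma_j)}e^U\rho\,dA\le4C_0L.\tag{4.1}$$
This defines the $j$-th tooth. It is relatively compact in $\mathbb B$, and its closure is disjoint from the closures of the earlier teeth, so the induction continues.

For $t\in[0,1]^N$, set
$$\Omega_t=D_s\cup\bigcup_j\tau_j\{x+iy:0\le y<t_j\gamma_j(x)\}.$$
The boundaries form a smooth family of smooth Jordan curves. Let $\varphi_t:\mathbb D\to\Omega_t$ be conformal with $\varphi_t(0)=0$ and $\varphi_t'(0)>0$. By the Kellogg–Warschawski estimates and kernel convergence, $\varphi_t$ and $\varphi_t'$ are jointly continuous on $[0,1]^N\times\overline{\mathbb D}$, and $\varphi_t'\neq0$. Koebe's theorem gives $\varphi_t'(0)\le4s$.

**Step 2: the fixed point.** Let $\pi_t:\partial\Omega_t\to\partial D_s$ be the diffeomorphism that sends $\tau_j(x+it_j\gamma_j(x))$ to $\tau_j(x)$ and is the identity elsewhere.

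For $w\in E$, let $\beta=\beta_{t,w}$ be the harmonic function on $\Omega_t$ whose boundary values make $\pi_t$ an isometry from $e^{\beta+w}\rho|dz|$ to $e^w\rho|dz|$. Note that
$$t_j=0\quad\Longrightarrow\quad\beta=0\ \text{ on }\{\chi_j\ne0\}.\tag{4.2}$$
The densities
$$\sigma_{t,w}=\big((e^{\beta+w}\rho)\circ\varphi_t\big)\,|\varphi_t'|$$
satisfy the hypotheses of Lemma 4 on $T=[0,1]^N\times E$.

Given $(t,w)\in T$ and $p\in\mathcal P$, put
$$q=p\circ\varphi_t^{-1},\qquad u=\beta+q,\qquad u^*=u+\theta q,\qquad\Lambda_j=\int_{\partial D_s}u\chi_j|dz|.$$
By (2.2), the condition $\operatorname{rad}(e^p\sigma_{t,w})\le4L$ bounds $p(0)$ independently of $\theta$. Using Harnack's inequality on $D_s$, fix $\theta>0$ so small that this condition implies $\theta q<\varepsilon/3$ on $K$.

Let $[x]_0^1$ be the point of $[0,1]$ nearest to $x$. Apply Lemma 4 to the continuous map
$$\Theta(t,w,p)=\Big(\big([t_j+\Lambda_j]_0^1\big)_{j=1}^N,\ Z(u^*|_K)\Big).$$
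We obtain $t,w,p$ with $t_j=[t_j+\Lambda_j]_0^1$ for all $j$, with $w=Z(u^*|_K)$, and with
$$\operatorname{rad}(e^p\sigma_{t,w})\le4L,\qquad\operatorname{dist}_{e^{u^*+w}\rho}(0,\partial\Omega_t)\ge L.\tag{4.3}$$

**Step 3: all $\Lambda_j$ vanish.** If $t_j>0$, the fixed point equation gives $\Lambda_j\ge0$. If $t_j=0$, then $\Lambda_j\ge0$ by (4.2), since $q\ge0$. Summing over $j$ gives $u(0)\ge0$.

Hence the harmonic function $U=u+w+\log|(\varphi_t^{-1})'|$ has $U(0)\ge c_0$. By Lemma 3,
$$\int_{\Omega_t}e^U\rho\,dA=\int_{\mathbb D}e^p\sigma_{t,w}\,dA\le4C_0L.$$
By (4.1), no $t_j$ equals $1$. The fixed point equation now gives $\Lambda_j\le0$. So $\Lambda_j=0$ for every $j$, and $u(0)=0$.

**Step 4: $u$ is small on $K$.** The constants in this step depend neither on $N$ nor on the teeth.

Write $u+w=\operatorname{Re}\psi$. By (2.2) and (4.3), $|\int_0^ze^\psi f|\le4L$ on $\Omega_t$. Cauchy's estimate on $D_s$ gives $e^{u+w}\rho\le4L/(s-|z|)$, so
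$$u(z)\le C+\log\frac1{s-|z|}.$$
Since $u(0)=0$, the mean of $|u|$ on a centred circle is twice the mean of $u^+$. Using the circle of radius $s\big(1-\frac1{|k|+2}\big)$, we find that the Fourier coefficients of $u|_{\partial D_s}$ satisfy
$$|\hat u(k)|\le C\log(2+|k|).$$

Let $P_z$ be the Poisson kernel of $D_s$ at $z\in K$, and choose $\xi_j\in I_j$. The function
$$a=P_z-\sum_jP_z(\xi_j)\chi_j=\sum_j\big(P_z-P_z(\xi_j)\big)\chi_j$$
satisfies $|a|\le C/N$ and $|a'|\le C$. By Step 3, $u(z)=\int_{\partial D_s}ua$. Split Parseval's sum at $|k|=N$ and apply the Cauchy–Schwarz inequality:
$$|u(z)|\le C\log N\,\big(N^{1/2}\|a\|_2+N^{-1/2}\|a'\|_2\big)\le CN^{-1/2}\log N.$$
Thus $N$ can be chosen at the outset so that $|u|<\varepsilon/3$ on $K$. Then $|u^*|<2\varepsilon/3$ on $K$.

Finally, by Walsh's theorem $u^*$ is a uniform limit of harmonic polynomials on the closed Jordan domain $\overline\Omega_t$. By (4.3) and the continuity of $Z$, a sufficiently close one has the required properties. ∎

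## 5. The plane and the disc

### The plane

The next lemma is a form of the classical minimum modulus argument for order $1/2$.

**Lemma 6.** *Let $\nu\ge0$ be a measure on $\mathbb C$ with smooth density and $\int|\zeta|^{-1/2}d\nu<\infty$. Put $V_\nu(z)=\int\log|1-z/\zeta|\,d\nu(\zeta)$. Then $e^{V_\nu}|dz|$ is complete.*

*Proof.* On $|z|=r$ we have $V_\nu\ge m(r):=\int\log\big|1-r/|\zeta|\big|\,d\nu$. For $t>0$,
$$\int_0^\infty\log|1-r/t|\,r^{-3/2}dr=0,$$
and the integrand is negative for $r<2t$ and positive for $r>2t$. So its integral over any $(r_1,\infty)$ is nonnegative. Its absolute value has integral $Ct^{-1/2}$, so Fubini's theorem gives $\int_{r_1}^\infty m(r)r^{-3/2}dr\ge0$. Therefore
$$\int_{r_1}^\infty e^{m(r)}dr\ge r_1^{3/2}\int_{r_1}^\infty(1+m(r))\,r^{-3/2}dr\ge2r_1.$$
As $r_1$ is arbitrary, $\int^\infty e^{m(r)}dr=\infty$. So every divergent path has infinite length. ∎

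**Lemma 7.** *Let $\mathbb B=\mathbb C$ and $\mu=\frac1{2\pi}\Delta\log\rho\,dA$. If $\int|z|^{-1/2}d\mu=\infty$, then (N) holds.*

*Proof.* Suppose (N) fails. Then $e^u\rho$ is integrable on some $S(-1,r)$, for some harmonic $u$.

For large $c$, each point $z=(\zeta+c)^2$ with $\operatorname{Re}\zeta>0$ is the centre of a unit disc contained in $S(-1,r)$. By the submean inequality, $u+\log\rho$ is bounded above as a function of $\zeta$ on the right half-plane. Its Riesz measure therefore satisfies the Blaschke condition
$$\int\frac{\operatorname{Re}\zeta}{1+|\zeta|^2}\,d\mu<\infty.$$
For large $z$ with $\operatorname{Re}z\ge0$, the integrand is comparable to $|z|^{-1/2}$. The opposite slit treats $\operatorname{Re}z\le0$ in the same way. So $\int|z|^{-1/2}d\mu<\infty$, a contradiction. ∎

**Proof of Theorem A.** If $\int|z|^{-1/2}d\mu=\infty$, apply Lemma 7 and Proposition 5. Otherwise $u=V_\mu-\log\rho$ is harmonic, and $e^u\rho|dz|$ is complete by Lemma 6. ∎

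### The disc

Call $\rho$ *locally tame* if each point of $\partial\mathbb D$ is the centre of a disc $U$ such that $\rho$ is tame on $U\cap\mathbb D$.

**Lemma 8.** *If $\rho$ is locally tame, there is a continuous subharmonic function $H$ on $\mathbb D$ with $\int_{\mathbb D}e^H\rho\,dA<\infty$.*

*Proof.* Write $z=e^{i\zeta}$, where $\zeta=x+iy$ and $x\in\mathbb R/2\pi\mathbb Z$. Choose finitely many short intervals $(\alpha_j,\beta_j)$ covering the circle, a small $y_0>0$, and harmonic functions $u_j$, so that $e^{u_j}\rho$ is integrable on $(\alpha_j-4y_0,\beta_j+4y_0)\times(0,4y_0)$.

We claim that
$$|u_j-u_k|(x+iy)\le Cy^{-3}\quad\text{for }x\in[\alpha_j,\beta_j]\cap[\alpha_k,\beta_k],\ 0<y<y_0.\tag{5.1}$$
Put $W_j=u_j+\log\rho$. Let $D$ be the disc with centre $x+iy_0$ and radius $y_0-y/2$. The submean inequality for $e^{W_j}$ gives $W_j\le C+2\log(1/y)$ on $D$. The submean inequality for $W_j$ gives $\int_DW_j\,dA\ge-C$. Hence $\int_D|W_j|\,dA\le C/y$. The disc $D$ contains the disc of radius $y/2$ about $x+iy$. The mean value property of $u_j-u_k=W_j-W_k$ on that disc gives (5.1).

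Define
$$V_j=\big\{0<y<\tfrac14\min(x-\alpha_j,\beta_j-x)\big\},\qquad\psi_j=\operatorname{Re}\big[(\zeta-\alpha_j)^{-4}+(\zeta-\beta_j)^{-4}\big].$$
Since $4\arctan\frac14<\frac\pi3$, the harmonic function $\psi_j$ is positive on the triangle $V_j$, and $\psi_j\ge cy^{-4}$ on its slanted sides. For small $y_1$, the triangles cover the strip $0<y<y_1$. On this strip set
$$H_0(\zeta)=\max\{u_j(\zeta)-\psi_j(\zeta):\zeta\in V_j\}.$$

Each endpoint of $(\alpha_j,\beta_j)$ lies in some $(\alpha_k,\beta_k)$, and $\psi_k$ is bounded near that endpoint. If $y_1$ is small, the corresponding slanted side of $V_j$ lies in $V_k$ within the strip, and (5.1) gives $u_j-\psi_j<u_k-\psi_k$ along it. So $H_0$ is locally a maximum of finitely many harmonic functions. Since $\psi_j>0$, the function $e^{H_0}\rho$ is integrable.

Return to the variable $z$, and take circles $|z|=s_1$ and $|z|=s_2$, with $s_1<s_2$, in the domain of $H_0$. For large $k$ there is a constant $c$ such that $H_1=H_0+k\log|z|$ is less than $c$ on the first circle and greater than $c$ on the second. Let $H$ equal $c$ inside the first circle, $\max(c,H_1)$ between the circles, and $H_1$ outside the second. ∎

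**Theorem 9.** *For $\mathbb B=\mathbb D$, the following are equivalent.*

1. *No metric $e^u\rho|dz|$ with $u$ harmonic is complete.*
2. *$\rho$ is locally tame.*
3. *There is $H$ as in Lemma 2.*
4. *The estimate (2.1) holds.*
5. *$\rho$ is tame on $\mathbb D$.*
6. *$hf$ is integrable on $\mathbb D$ for some holomorphic $h\not\equiv0$.*

*Proof.* Assume (1). By Proposition 5, (N) fails. So $\rho$ is tame on $S(1,r)$ and on $S(-1,r)$ for some $r<1$, which gives (2). Lemmas 8 and 2 give (2)⇒(3)⇒(4). The implications (4)⇒(1) and (5)⇒(6) are clear. For (6)⇒(3), take $H=\log|h/z^k|$, where $k$ is the order of $h$ at $0$.

It remains to prove (4)⇒(5). Given $r<1$, choose $c>0$ so that $\sigma(\zeta)=cr\rho(r\zeta)$ has boundary length at most $1$. Apply Lemma 4 with $T$ a point and $L=1$. By (2.2), we can take $\theta$ so small that $\theta p(0)\le1$.

Put $u_r(z)=\log c+p(z/r)$. The lower bound in Lemma 4 and (2.1) give $1\le Ce^{u_r(0)+1}$. The upper bound and Lemma 3 give $\int_{D_r}e^{u_r}\rho\,dA\le4C_0$. Let $r\to1$ and apply Lemma 1. ∎

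**Proof of Theorem B.** In the version with $A^1$ representations, (a) is (1) and (b) is (6). Also (4)⇒(d)⇒(1), and (b)⇒(c) is trivial. Applying (6)⇒(5) on each simply connected domain $U\cap\mathbb D$ shows that (c) implies (2).

For $n=3$, write $g=a/b$ with $a,b$ having no common zeros, and take $f=(b^2-a^2,i(b^2+a^2),2ab)$. If (5) holds with $u=\operatorname{Re}\psi$, then $ae^{\psi/2},be^{\psi/2}\in A^2$. Conversely, any $A^2$ representation of $g$ has the form $ka/kb$ with $k$ holomorphic, and it gives (6) with $h=k^2$. The same argument applies on $U\cap\mathbb D$. ∎

## 6. Surfaces of finite topology

In this section $G$ is full. On an end, write a lift as $\Phi=f\,dz$. Let $\mathbb B=\mathbb D$ at a hyperbolic end and $\mathbb B=\mathbb C$ at a puncture.

**Lemma 10.** *At a hyperbolic end or a fast puncture, there is a holomorphic map $\tilde f:\mathbb B\to\mathbb C^n\setminus\{0\}$ such that $\log|\tilde f|-\log|f|$ is bounded near the ideal boundary. At a fast puncture, $|\tilde f|$ satisfies (N).*

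*Proof.* Fix a circle $|z|=s_1$ in the end. Let $P_i$ be holomorphic on $\mathbb B$, with exactly the zeros that $f_i$ has in $|z|>s_1$. Splitting a Laurent series gives
$$f_i=P_i\,z^{k_i}e^{a_i+b_i},$$
where $k_i\in\mathbb Z$, $a_i$ is holomorphic on $\mathbb B$, and $b_i$ is holomorphic on $\{s_1<|z|\le\infty\}$. The functions $P_ie^{a_i}$ have no common zero. At a hyperbolic end, take them as the components of $\tilde f$.

At a fast puncture $G$ does not extend, so some ratio, say $f_1/f_2$, has an essential singularity. For each linear form $\lambda\ne0$, so does $\lambda(f)/f_1$ or $\lambda(f)/f_2$. By Picard's theorem, the forms $\lambda$ for which the zeros of $\lambda(f)$ accumulate at $\infty$ are dense. After a linear change of coordinates, we may therefore assume that each $P_i$ has infinitely many zeros.

Multiply $P_ie^{a_i}$ by a rational function asymptotic to $z^{k_i}$, whose poles are cancelled by zeros of $P_i$ and whose zeros are generic. This gives $\tilde f_i$. By Jensen's formula, fastness depends only on the circular means of $\log|f|$ up to $O(\log r)$. So Lemma 7 applies to $|\tilde f|$. ∎

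At a slow puncture, let $\nu$ be $\mu$ multiplied by a smooth cutoff that is supported in the end and equals $1$ near $\infty$.

**Lemma 11.** *A lift $f\,dz$ is complete at a slow puncture if and only if*
$$\log|f|=V_\nu+\kappa\log|z|+O(1)\quad\text{for some real }\kappa\text{ with }\kappa+\nu(\mathbb C)\ge-1.$$

*Proof.* Near $\infty$, $\log|f|-V_\nu$ is harmonic. So it equals $\kappa\log|z|+\operatorname{Re}\psi+O(1)$ for some entire $\psi$.

Suppose $\psi$ is constant. If $\nu(\mathbb C)<\infty$, then $G$ has finite area and extends across the puncture. In that case $V_\nu=\nu(\mathbb C)\log|z|+O(1)$, and the criterion is clear. If $\nu(\mathbb C)=\infty$, split off a smooth compactly supported part of $\nu$ of mass greater than $-\kappa$. Lemma 6, applied to the rest, shows that the lift is complete.

Now suppose that $\psi$ is nonconstant and the lift is complete. Put $V=V_\nu+|\kappa|\log(1+|z|^2)$. Then $e^{V+\operatorname{Re}\psi}|dz|$ is a smooth complete metric on $\mathbb C$ of nonpositive curvature. Moreover $V(z)\le B(|z|)$, where
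$$B(r)=\int\log(1+r/|\zeta|)\,d\nu+|\kappa|\log(1+r^2)$$
is increasing and $\int^\infty B(r)r^{-3/2}dr<\infty$.

By the Borel–Carathéodory inequality, there are $z_j\to\infty$ and $c>0$ with $\operatorname{Re}\psi(z_j)\le-c|z_j|$. By the Cartan–Hadamard theorem, the unit geodesic ball $\Omega_j$ about $z_j$ is a bounded Jordan domain. It omits $0$ for large $j$.

Beurling's estimate bounds the harmonic measure of $\partial\Omega_j\cap\{|z|\ge r\}$ at $z_j$ by $C(|z_j|/r)^{1/2}$. Let $H_j\ge V$ be the harmonic function on $\Omega_j$ with boundary values $V$. Then
$$H_j(z_j)\le B(|z_j|)+C|z_j|^{1/2}\int_{|z_j|}^\infty r^{-1/2}dB(r)=o(|z_j|^{1/2}).$$

In the flat metric $e^{H_j+\operatorname{Re}\psi}|dz|$, the distance from $z_j$ to $\partial\Omega_j$ is at least $1$. So its developing map has an inverse branch $\mathbb D\to\Omega_j$ sending $0$ to $z_j$. The Schwarz lemma and Koebe's theorem give
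$$e^{-H_j(z_j)-\operatorname{Re}\psi(z_j)}\le4|z_j|,$$
which is false for large $j$. ∎

### Proof of Theorem C

**Part 3.** By Lemma 11, the ratio of two complete lifts is meromorphic on $\Sigma$, with zeros and poles only at the punctures. Its orders there determine it up to a constant.

**Necessity in part 1.** Suppose $hf$ is integrable on a hyperbolic end, with $h\not\equiv0$. Factor $h$ as in Lemma 10. This gives a holomorphic $\tilde h\not\equiv0$ on $\mathbb D$ with $\tilde h\tilde f$ integrable. By Theorem 9, $|\tilde f||dz|$ is incomplete. Hence $|\Phi|$ is incomplete, for every lift $\Phi$.

Theorem 9 also shows that $h$ can be replaced by a zero-free function. A zero-free holomorphic function on an annulus has a square root, possibly after multiplication by $z$. This gives the $A^2$ formulation for $n=3$.

**Existence in parts 1 and 2.** Fix the desired purely imaginary periods. Define a finite set $P$ and an open surface $M'$ as follows.

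- In part 1, $P$ is the set of all punctures, and $M'$ is $M\cup P$ enlarged by thin collars beyond its boundary circles.
- In part 2, choose a fast puncture $p_\infty$. Then $P$ is the set of the other punctures, and $M'=\Sigma\setminus\{p_\infty\}$.

*Step 1: local lifts.* Each hyperbolic end and each $p\in P$ has a local lift that is complete there. At a hyperbolic end this follows from Lemma 10 and Theorem 9. At a fast puncture it follows from Lemma 10 and Proposition 5. At a slow puncture, take $e^{-\psi}z^k\Phi$ with $k$ large, in the notation of Lemma 11.

At $p\in P$, multiply the local lift $\Phi$ by a Laurent polynomial $h$, chosen as follows. By fullness, $h\mapsto\operatorname{Res}_p(h\Phi)$ maps the Laurent polynomials onto $\mathbb C^n$. Its kernel has finite codimension, so it contains elements with poles of arbitrarily high order at $p$. Choose $h$ with a pole of high order so that $\Phi_p=h\Phi$ has the desired period around $p$.

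Near $p$, the form $\Phi_p$ is still a complete lift. If the pole order is high enough, no nontrivial linear combination of its components is holomorphic at $p$. This is because orders of vanishing are bounded on a finite-dimensional space of germs.

*Step 2: a global lift.* Holomorphic line bundles on $M'$ are trivial. So there is a lift $\Phi_0$ on $M$ whose ratios to the chosen local lifts extend, holomorphically and without zeros, across $P$ and across the boundary circles. For every $\phi\in\mathcal O(M')$, the lift $e^\phi\Phi_0$ is complete at all these ends.

*Step 3: periods.* This step follows the multiplier method of [3]. Let $\mathcal K$ be the disjoint union of small closed discs $B_p$ about the points $p\in P$ and a bouquet of smooth loops in $M$ onto which $M'$ deformation retracts. The loops and the circles $\partial B_p$ form a basis of $H_1(M,\mathbb Z)$.

Let $\mathcal A(\mathcal K)$ be the space of continuous functions on $\mathcal K$ that are holomorphic in its interior. Since $M'\setminus\mathcal K$ has no relatively compact component, $\mathcal O(M')$ is dense in $\mathcal A(\mathcal K)$ by the Mergelyan–Bishop theorem.

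For $\phi\in\mathcal A(\mathcal K)$, let $\Pi(\phi)$ be the vector of integrals of $e^\phi\Phi_0$ over this basis. The map $\Pi$ is a submersion everywhere. Indeed, the loops and discs can be treated independently. On a loop, surjectivity of the differential follows from fullness. On $B_p$, failure of surjectivity would give a linear form $\lambda\ne0$ with $\int_{\partial B_p}h\,\lambda(\Phi_0)=0$ for all $h\in\mathcal A(B_p)$. Then $\lambda(\Phi_0)$ would be holomorphic at $p$, contrary to Step 1.

The map $\Pi$ also attains the desired value. On $B_p$, choose $\phi$ with $e^\phi\Phi_0=\Phi_p$. On a subarc $J$ of a loop, consider $\int_J(e^\phi-1)\Phi_0$ for $\phi$ supported in $J$. These values form an open set, by the submersion property. They form a dense set, because $e^\phi$ can approximate, boundedly and almost everywhere, any step function with nonzero values. Two disjoint subarcs therefore produce every value in $\mathbb C^n$.

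By density and the implicit function theorem, the set
$$\mathcal X=\{\phi\in\mathcal O(M'):e^\phi\Phi_0\text{ has the desired periods}\}$$
is nonempty. This proves part 1.

*Step 4: completeness at $p_\infty$.* Scale the coordinate at $p_\infty$ so that the end contains $\{|z|\ge1/2\}$ and this set misses $\mathcal K$. The set $\mathcal X$ is closed in $\mathcal O(M')$, so it is a Baire space.

Let $\mathcal X_L\subset\mathcal X$ be the open set of those $\phi$ for which the $|e^\phi\Phi_0|$-distance from $\{|z|=2\}$ to some circle $\{|z|=r\}$, $r>2$, exceeds $L$. It suffices to show that each $\mathcal X_L$ is dense. After absorbing a given element of $\mathcal X$ into $\Phi_0$, we must approximate $0\in\mathcal X$.

Let $K=\overline D_{r_0}$ with $r_0\ge3$. For $u\in\mathcal H(K)$, let $\psi_u$ be holomorphic on $D_{r_0}$ with real part $u$ and with $\psi_u(0)$ real. Let $\chi$ be a smooth function on $\Sigma$ that equals $1$ on $\{|z|\ge2\}$ and vanishes outside $\{|z|>1\}$.

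For large $k$ we have $H^1(\Sigma,\mathcal O(kp_\infty))=0$. So the equation $\bar\partial(Su)=\psi_u\bar\partial\chi$ has a solution $Su$ that is smooth except for a pole of order at most $k$ at $p_\infty$, and that depends linearly and continuously on $u$.

Since $\Sigma\setminus\mathcal K$ is connected, meromorphic functions on $\Sigma$ with poles only at $p_\infty$ are dense in $\mathcal A(\mathcal K)$. Choose linearly independent such functions $h_1,\dots,h_m$ so that $d\Pi_0$ is an isomorphism on their span. The implicit function theorem gives bounded continuous functions $c_i$ on a ball $\{\|u\|_K\le\varepsilon_0\}$, with $c_i(0)=0$, such that
$$\Pi\Big(-Su+\sum_ic_i(u)h_i\Big)=\Pi(0).$$
If $u$ is a harmonic polynomial in this ball, then
$$\phi_u=\chi\psi_u-Su+\sum_ic_i(u)h_i\in\mathcal X.$$

Let $Z(u)$ be the real part of the principal part of $-Su+\sum c_i(u)h_i$ at $p_\infty$. It is a harmonic polynomial of bounded degree, and it is bounded and continuous as a function of $u$. Extend $Z$ to $\mathcal H(K)$ by radial retraction onto the ball. On $\{|z|\ge2\}$ we have, uniformly for harmonic polynomials $u$ in the ball,
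$$\operatorname{Re}\phi_u=u+Z(u)+O(1).$$

Apply Proposition 5 to the map $\tilde f$ that Lemma 10 associates with $\Phi_0$. We obtain $u$ with $\|u\|_K$ arbitrarily small and $R(u+Z(u))$ arbitrarily large. The densities $e^{u+Z(u)}|\tilde f|$ are uniformly bounded on $\overline D_2$, so we can arrange that $\phi_u\in\mathcal X_L$. Also $\phi_u$ is arbitrarily small outside $\{|z|>r_0-1\}$. Since $r_0$ was arbitrary, $\mathcal X_L$ is dense. This proves part 2. ∎

## 7. Proofs of the corollaries

**Corollary D.** Suppose $g=a/b$ with $a,b\in A^2(\mathbb D)$. Jensen's formula and Jensen's inequality give
$$e^{2T(r,g)}\le C\int_0^{2\pi}(|a|^2+|b|^2)(re^{it})\,dt\qquad(r\ge1/2).$$
So $\int_0^1e^{2T(r,g)}dr<\infty$.

Next, a nonzero $k\in A^2(\mathbb D)$ satisfies $|k(z)|\le C/(1-|z|)$. Hence $(\xi-z)^2k(z)$ is bounded on a smaller disc internally tangent to $\partial\mathbb D$ at $\xi$. Therefore the zeros of $k$ in a Stolz angle at $\xi$ satisfy the Blaschke condition. This applies to $k=b$ and to $k=a-cb$ for every $c\in\mathbb C$.

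Thus either hypothesis of the corollary rules out condition (b) of Theorem B. ∎

**Corollary E.** Let $E$ be the given set and let $\pi:\mathbb D\to\widehat{\mathbb C}\setminus E$ be the universal covering. By the classical examples of Voss and Osserman [12, §8], $\pi$ is a complete Gauss map. By Theorem B, there is a point $\xi\in\partial\mathbb D$ near which $\pi$ is not a quotient of $A^2$ functions.

Fill in the punctures of $M$. By Ahlfors [1], the resulting bordered surface has a proper holomorphic map $\alpha$ onto $\mathbb D$. This map extends across each boundary circle, has no critical point on it, and maps it onto $\partial\mathbb D$. Hence $g=\pi\circ\alpha$ is integrable at no hyperbolic end.

The fibres of $\pi$ are infinite, so $g|_M$ omits exactly $E$. Apply Theorem C(1). ∎
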